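\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fX}{\mathfrak X}
\newcommand{\LS}{\mathcal{LS}}
\newcommand{\cExt}{\mathcal{E}xt}
\newcommand{\eps}{\epsilon}
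\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{How to smooth singular log structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Corti and Ruddat describe singular log structures on a toroidal crossing space $X$ as sections of a sheaf $\LS_X$, with the aim of constructing Fano and Calabi--Yau varieties by smoothing $X$. We prove such a smoothing theorem in dimension three, for the zero-mutable log singularities of Corti, Gr\"afnitz and Ruddat.

A projective Fano or Calabi--Yau toroidal crossing threefold with a zero-mutable log structure is the special fibre of a projective family that induces this log structure and whose general fibre has Gorenstein terminal singularities. In the Fano case $X$ is smoothable. The components of $X$ need not be toric.

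The proof uses neither log resolutions nor log Hodge--de Rham degeneration. We obtain local smoothings by dividing a Gross--Hacking--Keel family by a reflection, and show that their parameters absorb the obstructions to gluing.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{assumption}
The ground field is $\CC$. On $X$ and its finite order thickenings we use the analytic topology, unless we say otherwise.
\end{assumption}

A toroidal crossing threefold $X$ looks locally like the boundary of a Gorenstein toric fourfold. Two components meet along a surface, called a \emph{slab}, and three or more meet along a curve, called a \emph{joint}. Corti and Ruddat \cite{CR} construct a sheaf $\LS_X$ whose sections $s=(f_\rho)$ are collections of sections of line bundles on the slabs. They show that $s$ defines a log structure away from its zero locus $Z$. Their purpose is to obtain Fano and Calabi--Yau varieties by deforming $(X,s)$.

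The general smoothing theorem of \cite{FFR} requires the log singularities to be toroidal. This is too restrictive where $Z$ meets a joint. The log structures that arise from toric Fano threefolds have several branches of $Z$ through such a point, often tangent to the joint. Corti, Gr\"afnitz and Ruddat \cite{CGR} single out the \emph{zero-mutable} ones. They propose to smooth them by first finding log crepant log resolutions, whose existence they conjecture. We prove the smoothing theorem directly.

\subsection{Informal description of the results}

Let $p$ be a point of $Z$ on a joint with coordinate $u$. The slabs through $p$ are the rays of a fan in $\ZZ^2$. A smooth branch $Z_j$ of $Z$ gives a ray generator $m_j$ and an order of contact $\ell_j$ with the joint, and $\sum \ell_jm_j=0$. The log structure is zero-mutable at $p$ if mutations reduce these data to two opposite vectors of weight one.

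Away from $p$, a scattering diagram deforms $X$ along the joint. Its coefficients have poles at $p$, of unbounded order. The pairs $(m_j,\ell_j)$ define a divisor class $\alpha$ on a rational surface, and zero-mutability makes $\alpha$ a root. We write the scattering diagram in an auxiliary coordinate $v$ on the joint. The reflection in $\alpha$ is then a symmetry of the form $v\mapsto v^*=ct^r/v$, and all poles disappear in the coordinate
\[
u=v+v^*.
\]
This gives local smoothings, which depend on one arbitrary unit $b_j(u,t)$ for each branch.

We do not fix these local models in advance. At each order in $t$ we use the $b_j$ to cancel the obstruction to gluing. What remains of the obstruction space is governed by the ordinary cohomology of the strata of $X$ and of the curve $Z$.

\subsection{The main theorem and its discussion}

\begin{thm}[Theorem~\ref{main}]
Let $X$ be a projective toroidal crossing threefold and $s\in\Gamma(X,\LS_X)$ a zero-mutable section. Assume that $\omega_X^{-1}$ is ample, or that $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$.

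Then $X$ is the special fibre of a flat projective scheme over $\CC[[t]]$ that induces on $X\setminus Z$ the log structure defined by $s$, and whose geometric generic fibre has at worst Gorenstein terminal singularities.
\end{thm}

\begin{cor}\label{cor}
In the Fano case, $X$ is smoothable. This remains true if, at each point of $Z$ on a joint, the log datum is only a disjoint union of zero-mutable data. In the Calabi--Yau case of the theorem, $X$ is a flat limit of Calabi--Yau threefolds with at worst ordinary double points.
\end{cor}

The hypothesis on $s$ is a combinatorial condition at finitely many points. Away from the joints, $Z$ may have arbitrary reduced singularities. Some condition at the joints is needed: the discussion of the $A_n$ log structure in \cite{CGR} includes one with smooth branches that is not smoothable.

We do not settle the conjecture of \cite{CGR} on resolutions. We do not treat Deligne--Mumford stacks, and we do not claim that the nodes can be removed in the Calabi--Yau case.

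\subsection{Summary of earlier work}

Kawamata and Namikawa \cite{KN} smooth $d$-semistable Calabi--Yau varieties. Gross and Siebert \cite{GS2} smooth unions of toric varieties whose log structure is locally rigid. Felten, Filip and Ruddat \cite{FFR}, building on Chan, Leung and Ma \cite{CLM}, allow non-toric components and toroidal log singularities. Their method, developed further in \cite{Fe}, needs base change and Hodge--de Rham degeneration for reflexive log forms. Felten and Zach \cite{FZ} recently tested these properties on non-toroidal log singularities. They found many examples where they hold in dimension two, and none in dimension three.

Zero-mutability was introduced by Corti, Filip and Petracci \cite{CFP} for Laurent polynomials. Filip \cite{Fi} constructs the corresponding formal smoothings of affine toric threefolds. Corti, Hacking and Petracci \cite{CHP} smooth toric Fano threefolds from admissible Minkowski decomposition data. Log resolutions of particular zero-mutable log structures are studied in \cite{CR,CGR,Gra}.

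\subsection{This work in relation to earlier work}

Our local charts are those of Gross, Hacking and Keel \cite{GHK}, and we rely on the tropical vertex theorem \cite{GPS}. The relation between zero-mutability and $(-2)$-curves comes from \cite{CFP}, and the role of reflections as monodromy from \cite{GHK2}. For positive pairs, the fibres of the mirror family are identified in \cite{LZ}. We cannot assume positivity, and instead adapt the use of line bundles in Poisson deformation theory \cite{Na2}.

The vanishing of $H^2(X,T_X)$ in the Fano case follows the pattern of Tziolas \cite{Tz}. The idea of pairing obstructions on a Calabi--Yau threefold with line bundles goes back to \cite{KN,Gro}. What we add is the descent along the reflection, the control of the general fibre, and a gluing argument in which the local models vary.

\subsection{Description of contents}

In \S\ref{s2} we define zero-mutable sections. In \S\ref{s3} we construct the local smoothings, and in \S\ref{s4} we glue them. The final \S\ref{s5} contains examples.

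\section{Zero-mutable log structures}\label{s2}

\subsection{Toroidal crossing threefolds}

\begin{setup}
A \emph{toroidal crossing threefold} is a connected three-dimensional ggtc scheme $X=\coprod X_\eta^\star$, in the sense of \cite{CR}, with the following property. Each point of $X_\eta^\star$ has a neighbourhood isomorphic, as a stratified space, to an open subset of $\Spec\CC[\Sigma_\eta]\times\mathbb A^{\dim X_\eta}$. We call such a neighbourhood a \emph{chart}. Here $\CC[\Sigma_\eta]$ is the Stanley--Reisner ring, with monomials $\vartheta^m$, of a complete fan in the stalk $M_\eta$ of the relative ghost sheaf $\cM$.

The scheme $X$ is Gorenstein. The closed strata $X_\eta$ are normal with toric singularities, and $\omega_X|_{X_\eta}=\omega_{X_\eta}(\partial X_\eta)$, where $\partial X_\eta$ is the union of the smaller strata. We write $\sigma,\rho,\tau$ for components, slabs and joints. We choose a positive side for each slab, which gives a primitive normal $d_\rho$. In formulas at a joint we always reorient the slabs cyclically. The complex
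\begin{equation}\label{strata}
0\to\cO_X\to\bigoplus\cO_{X_\sigma}\to\bigoplus\cO_{X_\rho}\to\bigoplus\cO_{X_\tau}
\end{equation}
is exact in each chart.
\end{setup}

In a chart, a section $s$ of $\LS_X$ is a collection of functions $f_\rho$ satisfying the \emph{joint condition} $\prod_{\rho\supset\tau}f_\rho|_{X_\tau}\otimes d_\rho=1$. Put $Z_\rho=(f_\rho=0)$ and $Z=\bigcup Z_\rho$. By \cite[Theorem~4.3]{CR}, $s$ determines a log smooth structure on $X\setminus Z$ over the log point. Along a slab it is the one induced by
\[
x_+x_-=t^{\kappa_\rho}f_\rho ,
\]
where the \emph{kink} $\kappa_\rho>0$ is part of the ghost sheaf.

\subsection{Log data}

\begin{dfn}
A \emph{log datum} is a finite family $(m_j,\ell_j)_{j\in J}$ of primitive vectors $m_j\in\ZZ^2$, not necessarily distinct, and positive integers $\ell_j$, with $\sum\ell_jm_j=0$. Fix $k\in J$ and put $h=\sum_j\ell_j\max(m_k\wedge m_j,0)$. If $h\ge\ell_k$, the \emph{mutation} at $k$ replaces
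\[
(m_k,\ell_k)\ \text{ by }\ (-m_k,h-\ell_k),\qquad m_j\ \text{ by }\ m_j+\max(m_k\wedge m_j,0)\,m_k\quad(j\neq k),
\]
and discards the $k$th member if $h=\ell_k$. The datum is \emph{zero-mutable} if a sequence of mutations takes it to $\{(m,1),(-m,1)\}$.
\end{dfn}

This is the definition of \cite{CGR}, under their standing restriction to irreducible data, with the parts of their partitions listed separately.

\begin{dfn}
Let $s$ be a section such that each $Z_\rho$ is a reduced curve, possibly empty, that contains no joint and no zero-dimensional stratum. Assume that all branches $Z_j$ of $Z$ at a point $p$ on a joint $X_\tau$ are smooth. Let $m_j\in M_\tau$ generate the ray of the slab containing $Z_j$, and let $\ell_j$ be the intersection multiplicity of $Z_j$ with the joint at $p$. The joint condition makes $(m_j,\ell_j)$ a log datum. We call $s$ \emph{zero-mutable} if all these data are zero-mutable.
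\end{dfn}

Let $\mu_i$ be the ray generators of $\Sigma_\tau$ in counterclockwise order, let $\sigma_i$ be the cone spanned by $\mu_i,\mu_{i+1}$, and put $\xi_i=\vartheta^{\mu_i}$. For a primitive vector $m$, write $J_m=\{j\mid m_j=m\}$.

\begin{lem}\label{normal}
There is a chart $\Spec\CC[\Sigma_\tau]\times\mathbb A^1_u$ at $p$ in which the slab functions are
\begin{equation}\label{nf}
f_i=\prod_{j\in J_{\mu_i}}f_j,\qquad f_j=u^{\ell_j}+b_j(u)\,\xi_i,\qquad b_j(0)\neq0 .
\end{equation}
\end{lem}

\begin{proof}
Substitute $u+\sum c_i\xi_i$ for $u$, with general constants $c_i$. Every branch is now a graph over the $u$-axis, so \eqref{nf} holds up to units $g_i$. These units satisfy the joint condition. Rescaling the monomials of each component by a homomorphism $M_\tau\to\CC\{u\}^\times$ therefore achieves $g_i(0,u)=1$. The automorphism $\vartheta^m\mapsto\vartheta^mg_i^{\pm\mu_i\wedge m}$ of the component $\sigma_i$ is then the identity on both of its slabs, and removes $g_i$.
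\end{proof}

\subsection{Log deformations}\label{logdef}

Let $S$ be the finite set of points of $Z$ that lie on a joint or are singular on $Z$. Put $U=X\setminus S$. For $p\in S$, fix a small contractible Stein neighbourhood $V_p$ and put $U_p=V_p\setminus\{p\}$.

A \emph{log deformation of order $n$} of an open subset of $U$ is a flat thickening over $\CC[t]/(t^{n+1})$, with a log smooth lifting of the log structure off $Z$, that near $Z$ has the form
\begin{equation}\label{slabmodel}
x_+x_-=t^{\kappa_\rho}F,\qquad F\equiv f_\rho \bmod t .
\end{equation}
Let $\Theta$ be the direct image on $X$ of the sheaf of relative log vector fields on $X\setminus Z$. We use the following facts from \cite[Theorem~2.11]{GS1} and \cite[\S6]{FFR}. A log deformation of order $n-1$ lifts locally to order $n$. Any two lifts are locally isomorphic, and the automorphism sheaf of a lift is $\Theta$.

If $p\in S$ is not on a joint, a \emph{local model} at $p$ is any family \eqref{slabmodel} over $\CC[[t]]$. Since $f_\rho$ is reduced, its generic fibre has isolated singularities of type $cA$. The next section provides local models at the other points of $S$.

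\section{Construction of the local smoothings}\label{s3}

\begin{setup}
Fix a complete fan $\Sigma$ in $M=\ZZ^2$, with $\mu_i$ and $\sigma_i$ as above. Fix an integral piecewise linear function $\varphi$ with kinks $\kappa_i>0$, and a zero-mutable log datum whose vectors are among the $\mu_i$. Put $\ell(m)=\sum_{j\in J_m}\ell_j$, and let $\psi$ be an integral piecewise linear function with kinks $\ell(\mu_i)$. Let
\[
R=\CC[u,b_j^{\pm1}\ (j\in J)],\qquad A=R[[t]] .
\]
Angle brackets denote $t$-adically completed polynomial rings.
\end{setup}

\begin{thm}\label{local}
There is a $t$-adically complete flat $A$-algebra $B$, with $B/tB=R[\Sigma]$, that has the following properties. Substitute units $b_j(u,t)$ for the $b_j$, such that the branches \eqref{nf} at $t=0$ are distinct, and call the resulting formal family $\fX(b)$.
\begin{enumerate}
\item Away from the origin $p$, $\fX(b)$ is a log deformation of the log structure \eqref{nf}.
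\item Let $\eps\in\ZZ^J$ satisfy $\sum\ell_j\eps_j=0$. There is a line bundle on $\fX(b)\setminus Z$ which, near each point of $Z_j\setminus\{p\}$, has generators $y_\pm$ over $\{x_\pm\neq0\}\cup\{F\ne0\}$ with $y_-=F^{-\eps_j}y_+$.
\item The generic fibre of the completed local ring of $\fX(b)$ at $p$ has only isolated compound Du Val singularities.
\end{enumerate}
\end{thm}

In (1) and (2) the $b_j$ are power series in $t$ whose coefficients are holomorphic on a fixed disc. In (3) they may be any units of $\CC[[u,t]]$. The families $\fX(b)$ are our \emph{local models} on joints.

\subsection{The reflection}

Let $\bar Y$ be a smooth projective toric surface whose fan refines $\Sigma$, with boundary divisors $\bar D_m$. Blow up one general point of $\bar D_{m_j}$ for each $j$. Call the resulting surface $Y$, the exceptional curves $E_j$, and the strict transforms $D_m$. We allow further blow-ups of corners of the boundary without change of notation. Define classes on $Y$ by
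\[
L=\sum\varphi(m)\bar D_m,\qquad \alpha=\sum\psi(m)\bar D_m-\sum\ell_jE_j .
\]
The class $\alpha$ is characterized by $\alpha\cdot D_m=0$ for all $m$ and $\alpha\cdot E_j=\ell_j$. Strict convexity of $\varphi$ gives $r:=L\cdot\alpha=\sum\ell_j\varphi(m_j)>0$.

A class $\beta$ has \emph{type} $(m,k)$ if $\beta\cdot D_m=k>0$ and $\beta$ has degree zero on the other boundary divisors. It is determined by the numbers $\gamma_j=\beta\cdot E_j$, which satisfy $\sum\gamma_jm_j=-km$. Let $N_\beta$ be the genus zero relative Gromov--Witten invariant counting curves of class $\beta$ that meet the boundary in one point. We use three facts from \cite[Theorem~5.4]{GPS} and \cite[\S3.1, \S3.4]{GHK}.
\begin{enumerate}
\item[(a)] $N_\beta$ is unchanged by corner blow-ups and by deformations of the pair.
\item[(b)] $N_{kE_j}=(-1)^{k-1}/k^2$. Every other class with $N_\beta\ne0$ has $\gamma\in\NN^J$.
\item[(c)] Give $\CC[w^M][[q_j]]$ the Poisson bracket $\{w^m,w^{m'}\}=(m\wedge m')w^{m+m'}$. To the ray through $m$ attach the Hamiltonian
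\[
\sum_{j\in J_m}\mathrm{Li}_2(-q_jw^{m})+\sum_{k,\beta}N_\beta\,q^\gamma w^{-km},
\]
where $\beta$ has type $(m,k)$ and $\gamma\in\NN^J$. Then the composite of the flows $\exp\{H,\cdot\}$ of these Hamiltonians $H$, in counterclockwise order, is the identity.
\end{enumerate}

\begin{lem}\label{reflection}
We have $\alpha^2=-2$. If $\beta^*=\beta+(\alpha\cdot\beta)\alpha$, then $N_{\beta^*}=N_\beta$.
\end{lem}

\begin{proof}
Consider the mutation at $k$. After corner blow-ups, $M\to M/\ZZ m_k$ defines a ruling of $Y$. Its fibre class $\mathfrak f$ satisfies $\alpha\cdot\mathfrak f=h$. Contracting the curve $\mathfrak f-E_k$ instead of $E_k$ presents $Y$ as a blow-up of another toric surface, and changes the $m_j$ by the mutation rule. Since $\alpha\cdot(\mathfrak f-E_k)=h-\ell_k$, the mutated datum defines the same class $\alpha$. Here we keep discarded members, with weight zero.

We thus reach a presentation with two opposite vectors of weight one and all other weights zero. One more such change gives $\alpha=E-E'$, where $E$ and $E'$ are exceptional curves over the same boundary divisor. Interchanging the two blown-up points along a path is a deformation of the pair with monodromy $\beta\mapsto\beta^*$. Now apply (a).
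\end{proof}

\subsection{The wall functions}

Write $b^\ell=\prod b_j^{\ell_j}$ and
\[
\wt A=A[v]/(v^2-uv+b^\ell t^r),\qquad v^*=u-v .
\]
The involution $v\mapsto v^*$ of $\wt A$ has invariant ring $A$. For a class $\beta$ put
\[
z^\beta=t^{L\cdot\beta}\,v^{\alpha\cdot\beta}\prod_j b_j^{E_j\cdot\beta}\in\wt A[t^{-1}]^\times .
\]
Then $z^{E_j}=v^{\ell_j}/b_j$ and $z^\alpha=v^*/v$. Hence $(z^\beta)^*=z^{\beta^*}$.

Let $\Pi$ be the lattice of classes $\eps=\eps_0\alpha+\sum\eps_jE_j$. It is stable under the reflection. In the coordinates $t,v,b$, the derivation $\partial_\eps=\eps_0v\partial_v+\sum\eps_jb_j\partial_{b_j}$ satisfies $\partial_\eps z^\beta=(\eps\cdot\beta)z^\beta$. For a primitive vector $m$ and a variable $\xi$, put $H_m=\sum N_\beta z^\beta\xi^{-k}$, summed over all classes of type $(m,k)$ with $k>0$. Define
\[
F_m=\exp(-\xi\partial_\xi H_m)\prod_{j\in J_m}b_j\xi,\qquad
G_{\eps,m}=\exp(\partial_\eps H_m)\prod_{j\in J_m}\xi^{-\eps_j}.
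\]
By construction,
\begin{equation}\label{GF}
\xi\partial_\xi\log G_{\eps,m}=-\partial_\eps\log F_m .
\end{equation}

\begin{lem}\label{walls}
The function $F_m$ lies in $A\langle\xi^{\pm1}\rangle$, and
\[
F_m\equiv\prod_{j\in J_m}(u^{\ell_j}+b_j\xi)\bmod t .
\]
The function $G_{\eps,m}$ is a unit of $\wt A\langle\xi^{\pm1}\rangle[F_m^{-1}]$, and $G_{\eps,m}^*=G_{\eps^*,m}$. Modulo any power of $t$, both functions equal $1$ for all but finitely many $m$.
\end{lem}

\begin{proof}
Adding a rational linear function makes $\varphi$ positive away from the origin. So there is $c>0$ such that, for $\gamma\in\NN^J$,
\[
L\cdot\beta=\sum\gamma_j\varphi(m_j)+k\varphi(m)\ge c\sum\gamma_j .
\]
By (b), $L\cdot\beta$ is positive and tends to infinity on the classes with $N_\beta\neq0$, apart from the $kE_j$. By Lemma~\ref{reflection} the same holds for $L\cdot\beta^*$, apart from the $kE_j^*$.

One of $\alpha\cdot\beta$ and $\alpha\cdot\beta^*$ is nonnegative. Since $z^\beta=(z^{\beta^*})^*$, it follows that $z^\beta\in t^{\min(L\cdot\beta,\,L\cdot\beta^*)}\wt A$. Summing the contributions of $kE_j$ and $kE_j^*$, we find, up to factors in $1+t\wt A\langle\xi^{-1}\rangle$,
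\begin{align*}
F_m&=\prod_{j\in J_m}b_j\xi\,(1+z^{E_j}/\xi)(1+z^{E_j^*}/\xi),\\
G_{\eps,m}&=\prod_{j\in J_m}\xi^{-\eps_j}(1+z^{E_j}/\xi)^{\eps\cdot E_j}(1+z^{E^*_j}/\xi)^{\eps\cdot E_j^*}.
\end{align*}
The $j$th factor of $F_m$ is $v^{\ell_j}+(v^*)^{\ell_j}+b_j\xi+(vv^*)^{\ell_j}/(b_j\xi)$, which is $u^{\ell_j}+b_j\xi$ modulo $t$. Finally, Lemma~\ref{reflection} gives $F_m^*=F_m$ and $G_{\eps,m}^*=G_{\eps^*,m}$.
\end{proof}

\subsection{The family and its rank one sheaves}

\begin{construction}
Let $\vartheta_i^m$, for $m\in M$, be the multiplicative extension of the monomials of $\sigma_i$. For each $i$, choose $e\in M$ with $\mu_i\wedge e=1$, and put
\[
B_i=A\langle\xi^{\pm1},x_+,x_-\rangle/(x_+x_--t^{\kappa_i}F_{\mu_i}),\qquad
\xi=\vartheta^{\mu_i},\quad x_+=\vartheta_i^e,\quad x_-=\vartheta_{i-1}^{-e}.
\]
Both $B_i\langle x_+^{-1}\rangle$ and $B_{i+1}\langle x_-^{-1}\rangle$ are the ring $A\langle\vartheta_i^M\rangle$. Identify them by the counterclockwise composite, over the primitive vectors $m$ inside $\sigma_i$, of
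\[
\theta_m\colon\vartheta_i^{m'}\longmapsto\vartheta_i^{m'}F_m(\vartheta^m)^{-m\wedge m'} .
\]
This defines a formal scheme $\fX^\circ$. Its special fibre $X^\circ$ is the complement of the joint in $\Spec R[\Sigma]$. Put $B=H^0(\fX^\circ,\cO)$.

A tilde denotes base change to $\wt A$. For $\eps\in\Pi$, we define a sheaf $\cF_\eps$ on $\wt\fX^\circ$. On $\Spec\wt B_i$ it is the reflexive module that is free over $\{x_\pm\neq0\}$, with generators $y_\pm$ related by $y_-=G_{\eps,\mu_i}\,y_+$. For one fixed $i$ we multiply this transition function by $z^\eps$. Across an interior ray $m$ we relate the generators in the same way, by $G_{\eps,m}$. The involution takes $\cF_\eps$ to $\cF_{\eps^*}$.
\end{construction}

Let $A'=A\langle u^{-1}\rangle$, regarded as an $\wt A$-algebra through the root $v\equiv u$. Put $\vartheta^m=t^{\varphi(m)}v^{\psi(m)}w^m$. Let $\widehat P$ be the completion of the toric ring $A'[\vartheta^m\mid m\in M]$ along the joint, that is, along the ideal generated by $t$ and the $\vartheta^m$ with $m\ne0$.

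\begin{lem}\label{joint}
Modulo any power of $t$, the pull-back of $\fX^\circ$ to the punctured formal neighbourhood of the joint over $\{u\neq0\}$ is isomorphic to the complement of the joint in $\Spec\widehat P$. The sheaf $\cF_\eps$ becomes the restriction of a reflexive $\widehat P$-module, which is free if $\eps_0=0$.
\end{lem}

\begin{proof}
Substitute $q_jw^{m_j}=z^{-E_j}\vartheta^{m_j}$ in (c). Then $q^\gamma w^{-km}=z^\beta(\vartheta^m)^{-k}$. The flow across the ray $m$ becomes the automorphism
\[
w^{m'}\longmapsto w^{m'}\bigl(v^{-\ell(m)}F_m\bigr)^{-m\wedge m'}
\]
of $\widehat P$, in which $v^{-\ell(m)}F_m$ is a unit. For interior rays this is $\theta_m$.

In $\widehat P[\xi^{-1}]$ we have $\vartheta_i^e\vartheta_{i-1}^{-e}=t^{\kappa_i}v^{\ell(\mu_i)}$. So $B_i$ pulls back to this localization in two ways: by sending $x_+$ to $\vartheta_i^e$, or by sending $x_-$ to $\vartheta_{i-1}^{-e}$. The two differ by the flow across $\mu_i$. The pull-back of $\fX^\circ$ is therefore glued from localizations of $\widehat P$ by the flows. These are automorphisms of all of $\widehat P$, and their composite is trivial. Changing the identification of each chart by a partial composite makes all transition maps the identity.

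For $\cF_\eps$, adjoin a variable $y$ with $\{w^m,y\}=0$ and $\{g,y\}=\partial_\eps(g)y$ for $g\in A'$. The Hamiltonians in (c) lie in the completed Lie algebra spanned by monomials with nonzero $w$-exponent. This Lie algebra acts faithfully on the $w^m$. Hence the composite of the flows also fixes $y$.

Let $y_i=yw^{a_i}$ be the monomial multiple of $y$ that Poisson commutes with the $\vartheta_i^m$. Then $a_i-a_{i-1}=\eps_0\ell(\mu_i)\mu_i$. The flow across a ray $m$ inside $\sigma_i$ multiplies $y_i$ by $G_{\eps,m}$. In the flow across $\mu_i$, the $j$th dilogarithm contributes the factor $(1+z^{-E_j}\xi)^{\eps\cdot E_j}$. Using $\eps\cdot E_j=\eps_0\ell_j-\eps_j$, we find that this flow takes $y_{i-1}$ to $c_iG_{\eps,\mu_i}y_i$, where
\[
c_i=\prod_{j\in J_{\mu_i}}\bigl(t^{\varphi(m_j)}v^{\psi(m_j)}\bigr)^{\eps_0\ell_j}z^{-(\eps\cdot E_j)E_j}.
\]
Since $\prod_j(t^{\varphi(m_j)}v^{\psi(m_j)})^{\ell_j}=z^{\alpha+\sum\ell_jE_j}$, we have $\prod c_i=z^\eps$. After rescaling the $y_i$ by monomials in $t,v,b$, they therefore have exactly the transition functions of $\cF_\eps$.

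Take the divisorial monomial module that is generated by $y_i$ at the generic point of the $i$th component. Each flow multiplies every monomial by a unit, so it preserves this module. This is the required module. If $\eps_0=0$, then all $y_i$ are unit multiples of $y$, and the module is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}, except for part {\rm(3)}]
The obstruction to lifting a function on $\fX^\circ$ from one order in $t$ to the next lies in $H^1(X^\circ,\cO)$. This is a free $R$-module, so it injects into its localization at $u$. It is a local cohomology group along the joint, so completing along the joint does not change it. After these two operations the obstruction vanishes, by Lemma~\ref{joint}. Thus all functions lift, $B$ is flat over $A$, and $B/tB=R[\Sigma]$.

Over $\{u\ne0\}$, the completion of $B$ along the joint is $\widehat P$. With the charts $B_i$ and Lemma~\ref{walls}, this proves (1).

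In (2), take $\eps_0=0$. Then $\eps\cdot\alpha=\sum\ell_j\eps_j=0$, so $\eps^*=\eps$. The functions $G_{\eps,m}$ are defined over $A$, and $z^\eps$ is a unit. Near a point of $Z_j\setminus\{p\}$, the transition function is a unit times $F^{-\eps_j}$. By Lemma~\ref{joint} and formal gluing \cite[Tag 05E5]{St}, the sheaf extends across the punctured joint as a line bundle.
\end{proof}

\subsection{The generic fibre}

We use three general results. All schemes in them are excellent over $\QQ$ and have dualizing complexes.
\begin{enumerate}
\item[(i)] If $D$ is a semi-log canonical Cartier divisor on a normal Gorenstein threefold $W$, then $(W,D)$ is log canonical near $D$. See \cite{Ka}, and \cite[\S10]{BMP} for excellent threefolds.
\item[(ii)] A klt scheme has a small projective $\QQ$-factorial modification \cite[\S22]{LM}.
\item[(iii)] Let $B'$ be a $t$-adically complete normal domain, and $p$ a closed point with $\dim B'_p\ge4$. Every reflexive coherent formal sheaf on the completion of $\Spec B'\setminus\{p\}$ along $t=0$ is the completion of a coherent sheaf. This is a case of algebraization in cohomological dimension one \cite[Tag 0EJJ]{St}; reflexivity gives the $(2,3)$-inequalities required there.
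\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{local}\,{\rm(3)}]
Specialize to $A=\CC[[u,t]]$ and keep the same notation. Put
\[
W=\Spec\wt B[t^{-1}],\qquad C=\Spec\wt A[t^{-1}] .
\]
With $v'=v^*/b^\ell$ we have $\wt A=\CC[[v,v',t]]/(vv'-t^r)$. So $C$ is a regular curve, on which $\delta=v\partial_v-v'\partial_{v'}$ vanishes nowhere.

We show that the fibres of $W\to C$ have finitely many singular points in all, and that these are Du Val. The geometric fibres are those of $\Spec B[t^{-1}]\to\Spec A[t^{-1}]$. Hence every singular point of $\Spec B[t^{-1}]$ is isolated and lies on a Du Val Cartier divisor, as required.

\smallskip
\textbf{Step 1} \emph{$W$ has isolated canonical singularities.}
The branches $Z_j$ are distinct, so $F_{\mu_i}$ and $\partial_\xi F_{\mu_i}$ generate the unit ideal of $\wt A\langle\xi^{\pm1}\rangle$. Along the joints the family is toric, away from $p$. So the closure of the singular locus of $W\to C$ meets $t=0$ only in $p$. This locus is therefore finite. Moreover $\wt B$ is Gorenstein and regular in codimension one, hence normal.

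Let $c\in C$ be a closed point. The normalization of its closure is the spectrum of a complete discrete valuation ring. Over it we have a family with generic fibre $W_c$ and semi-log canonical special fibre $\Spec\CC[\Sigma]$. By (i), $W_c$ is log canonical. By (i) again, $(W,W_c)$ is log canonical. Since $W_c$ is Cartier, the singular points of $W$ are canonical.

\smallskip
\textbf{Step 2} \emph{The sheaves $\cF_\eps$ are algebraic.}
The special fibre of $\Spf\wt B$ has two joints, $\{v^*=0\}$ and $\{v=0\}$, which meet at $p$. By Lemma~\ref{joint} and formal gluing, $\cF_\eps$ extends as a reflexive sheaf across the first joint minus $p$. The same lemma for $\eps^*$, transported by the involution, extends it across the second. By (iii), $\cF_\eps$ comes from a reflexive $\wt B$-module of rank one. Choose a nonzero section $s_\eps$.

\smallskip
\textbf{Step 3} \emph{A rational lift of $\delta$.}
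The $\wt A$-linear Poisson bracket with $\{\vartheta_i^m,\vartheta_i^{m'}\}=(m\wedge m')\vartheta_i^{m+m'}$ is regular on the charts and is preserved by the gluing. Let $\eps$ run through the basis $\alpha,E_j$ of $\Pi$, and put $c_\alpha=\delta\log v$ and $c_{E_j}=\delta\log b_j$. Then $\delta\log F_m=\sum c_\eps\,\partial_\eps\log F_m$.

Extend $\delta$ to the $i$th component by $\delta\vartheta_i^m=0$. Let $\theta$ be the transition map across a ray $m$, either an interior ray or a slab. By \eqref{GF},
\[
\theta\delta\theta^{-1}=\delta-\sum c_\eps\{\log G_{\eps,m},\cdot\}.
\]
Across this ray, the function that represents $s_\eps$ is transformed by $\theta$ and multiplied by $G_{\eps,m}$, up to a constant. Hence
\[
\wt\delta=\delta-\sum c_\eps\{\log s_\eps,\cdot\}
\]
is independent of the chart. Multiply it by a power of $t$ and by a nonzero function that vanishes sufficiently on the divisors $\operatorname{div}s_\eps$. The result preserves every $\wt B_i$, and hence $\wt B$. So $\wt\delta$ is a rational vector field on $W$ that lifts $\delta$.

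The closure of a prime divisor of $W$ meets $t=0$ in a surface, so it meets one of the charts. The formula for $\wt\delta$ then shows the following. If $\operatorname{div}g_\eps=N\operatorname{div}s_\eps$ at a codimension one point of $W$, for all $\eps$, then
\begin{equation}\label{lift}
\wt\delta+\frac1N\sum c_\eps\{\log g_\eps,\cdot\}
\end{equation}
is regular at that point.

\smallskip
\textbf{Step 4} \emph{Simultaneous resolution.}
Let $W'\to W$ be a small $\QQ$-factorial modification, given by (ii). Fix a closed point $c\in C$ with local parameter $\varpi$, and a point $q\in W'_c$. Near $q$ we can choose $N$ and $g_\eps$ as above. The field \eqref{lift} is regular in codimension one, hence regular, and it takes $\varpi$ to a unit. Zariski's lemma gives
\[
\widehat\cO_{W',q}\cong\widehat\cO_{W'_c,q}[[\varpi]].
\]
The left side is regular after inverting $\varpi$, so $W'_c$ is regular at $q$. Thus $W'_c\to W_c$ is a crepant resolution, and $W_c$ is Du Val.
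\end{proof}

\section{The local smoothings glue}\label{s4}

\subsection{Statement of the main result and road-map of its proof}

\begin{thm}\label{main}
Let $X$ be a projective toroidal crossing threefold and $s$ a zero-mutable section of $\LS_X$. Assume that $\omega_X^{-1}$ is ample, or that $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$. Then there is a flat projective $\CC[[t]]$-scheme with special fibre $X$ that induces the log structure of $s$ on $X\setminus Z$. Its geometric generic fibre has at worst Gorenstein terminal singularities.
\end{thm}

A \emph{glued deformation of order $n$} consists of a log deformation $U_n$ of $U$ and, for each $p\in S$, a local model at $p$ whose truncation is identified with $U_n$ over $U_p$. It defines a flat thickening of $X$.

Suppose given one of order $n-1$. Cover $X$ by the $V_p$ and by Stein open subsets of $U$. Lift the deformation over $V_p$ by the local model, and arbitrarily elsewhere. The overlaps lie in $U$, so by \S\ref{logdef} the obstruction to gluing these lifts is a class
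\[
o\in H^2(X,\Theta).
\]
In \S\ref{var} we find a subspace $I\subset H^2(X,\Theta)$ such that changing the local models in order $t^n$ changes $o$ by an arbitrary element of $I$. In \S\ref{fano} and \S\ref{cy} we prove that $o\in I$.

\subsection{Varying the slab functions}\label{var}

Let $\cN\subset\bigoplus\cO_{X_\rho}(Z_\rho)$ be the sheaf of tuples $(h_\rho)$ with $\sum_{\rho\supset\tau}h_\rho d_\rho=0$ on every joint. Its sections are the logarithmic derivatives $\dot f_\rho/f_\rho$ of first order variations of $s$. The Lie derivative of $s$ gives an $\cO_X$-linear map $\Phi\colon T_X\to\cN$.

In a chart, a vector field on $X$ is a collection of log vector fields $\theta_\sigma$ on the components that agree as vector fields on the slabs. Their difference across $\rho$ is then $g_\rho d_\rho$ for a function $g_\rho$, and
\[
\Phi(\theta)_\rho=\theta(f_\rho)/f_\rho-g_\rho .
\]
The kernel of $\Phi$ is $\Theta$. Tensoring \eqref{strata} with $M_\eta^\vee$ shows that $\theta\mapsto(g_\rho)$ maps onto the subsheaf
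\[
\cN_0=\cN\cap\bigoplus\cO_{X_\rho}.
\]
Hence $\Phi$ is surjective off $Z$, where we can take $f_\rho=1$. It is also surjective along $Z\cap U$, where $f_\rho$ is a coordinate. So we have an exact sequence
\begin{equation}\label{basic}
0\to\Theta\to T_X\xrightarrow{\ \Phi\ }\cN'\to0,\qquad \cN'\subset\cN,\quad \cN'|_U=\cN|_U .
\end{equation}

We define subsheaves $\cN_1\subset\cN_2\subset\cN$, equal to $\cN$ except at the points $p\in S$ on joints. At such a point, in the chart of Lemma~\ref{normal}, put
\[
\cN_1=\cN_0+\sum_j\cO\cdot\xi/f_j,\qquad \cN_2=\cN_1+\cO\cdot\Phi(\partial_u).
\]
Here $\xi/f_j$ is placed on the slab containing $Z_j$, and $\xi$ is the monomial coordinate of that slab.

Let $\wt Z$ be obtained from $\coprod Z_\rho$ by separating the branches at the points on joints. Call the points over $p$ on these branches $p_j$. Take residues along $Z$, using the generator $d\log\xi\wedge du$ of $\omega_X|_{X_\rho}$. The section $\xi/f_j$ gives a generator of $\omega_{Z_j}$, and $\Phi(\partial_u)$ gives $\pm d\log\xi|_{Z_j}$, with the same sign for all $j$. Therefore
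\begin{equation}\label{quot}
\cN_1/\cN_0=\omega_{\wt Z}\otimes\omega_X^{-1},\qquad \cN_2/\cN_0=\cQ\otimes\omega_X^{-1}.
\end{equation}
Here $\cQ\supset\omega_{\wt Z}$ allows simple poles at the $p_j$, with residues proportional to $(\ell_j)_j$.

\begin{lem}\label{KS}
We have $\cN'\subset\cN_2$. Let $I$ be the image of the composite
\[
H^0(X,\cN_2/\cN')\to H^1(X,\cN')\to H^2(X,\Theta).
\]
Changing the local models in order $t^n$ changes $o$ by an arbitrary element of $I$.
\end{lem}

\begin{proof}
Let $p$ be on a joint. If $\theta(u)=0$, then $\theta$ is a multiple of $\xi\partial_\xi$ on each slab, so $\Phi(\theta)\in\cN_1$. Hence $\cN'\subset\cN_2$. Every element of $\cN_0$ is the tuple $(g_\rho)$ of such a $\theta$, so $\cN_2=\cN'+\sum\cO\cdot\xi/f_j$. A multiple of $\xi$ on one slab lies in $\cN'$: it is the image of a multiple of $\xi d_\rho$ on one adjacent component. So $\cN_2/\cN'$ is spanned at $p$ by the sections
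\[
\sum_jc_j(u)\,b_j\xi/f_j ,
\]
with polynomials $c_j$. These are the variations $\dot f/f$ produced by $b_j\mapsto b_j(1+\nu c_j)$, where $\nu$ is a parameter. If $p$ is not on a joint, every section of $\cN$ is produced by some $F\mapsto F+\nu c$.

In both cases we have a family of local models with parameter $\nu$, locally trivial in $\nu$ over $U_p$. The models at $\nu=0$ and $\nu=t^n$ agree to order $n-1$. In order $n$ they differ by the Kodaira--Spencer class of $\partial_\nu$ at $t=0$, which lies in $H^1(U_p,\Theta)$. At $t=0$ the scheme is constant and only the slab functions move. So this class is, up to sign, the coboundary of $\dot f/f$ in \eqref{basic}. The obstruction $o$ changes by its Mayer--Vietoris image in $H^2(X,\Theta)$.
\end{proof}

\subsection{The Fano case}\label{fano}

\begin{pro}\label{pfano}
If $\omega_X^{-1}$ is ample, then $H^1(X,\cN_1)=0$ and $I=H^2(X,\Theta)$.
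\end{pro}

\begin{proof}
Filter $\cN_0$ by vanishing on the joints and on the zero-dimensional strata. The graded pieces are sums of sheaves $\cO_{X_\eta}(-\partial X_\eta)=\omega_{X_\eta}\otimes\omega_X^{-1}$, with $\eta$ a slab, a joint or a point. Kodaira vanishing gives $H^1(\cN_0)=0$. Since $\wt Z$ is reduced, $H^1(\omega_{\wt Z}\otimes\omega_X^{-1})=0$. By \eqref{quot}, $H^1(\cN_1)=0$, and so $H^1(\cN_2)=0$.

Next we show that $H^2(T_X)=0$. Write $\Omega^{[a]}$ for reflexive differentials. The vector fields that vanish on all slabs form the subsheaf $\bigoplus\Omega^{[2]}_{X_\sigma}\otimes\omega_X^{-1}$. The quotient embeds in $\bigoplus T_{X_\rho}$. Away from the zero-dimensional strata, it contains the fields that vanish on all joints, which form $\bigoplus\Omega^{[1]}_{X_\rho}\otimes\omega_X^{-1}$. What remains is supported in dimension at most one.

On a variety with toric singularities, $\Omega^{[a]}$ is the $a$th piece of the Du Bois complex. Hence $H^q(X_\eta,\Omega^{[a]}\otimes\omega_X^{-1})=0$ for $a+q>\dim X_\eta$; see \cite{Da,GNPP}. This applies to both sheaves with $q=2$, so $H^2(T_X)=0$. Both maps in Lemma~\ref{KS} are therefore surjective.
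\end{proof}

\subsection{The Calabi--Yau case}\label{cy}

\begin{pro}\label{pcy}
If $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$, then $o\in I$.
\end{pro}

By duality $H^2(X,\cO_X)=0$. Put $\Omega^1_{\log}=\Theta^\vee$. On $U$ the sheaf $\Theta$ is maximal Cohen--Macaulay: it is locally free off $Z$, and along $Z$ we use \eqref{basic}. Since $X$ has depth three,
\[
H^2(X,\Theta)^\vee=\Ext^1_X(\Theta,\cO_X)=H^1(U,\Omega^1_{\log}).
\]
We will construct classes in this space that kill $o$, and show that their span contains $I^\perp$. We begin with some preliminaries.

Let $\wt\Omega^a$ be the sheaf of tuples of reflexive $a$-forms on the components that agree on the slabs. By descent along the strata, it is the $a$th piece of the Du Bois complex of $X$ \cite{Da,GNPP}. Thus $H^q(X,\wt\Omega^a)=\Gr_F^aH^{a+q}(X,\CC)$.

The normals $d_\rho$ embed $\cM$ in $\bigoplus\ZZ_{X_\rho}$. Let $\cR_0\subset\bigoplus\cO_{X_\rho}$ be the $\cO_X$-module that it generates. On $U$, put
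\[
\cM_!=\ker(\cM\to\ZZ_Z),\qquad \cR=\ker(\cR_0\to\cO_Z).
\]
Let $\cG$ be the direct image from $X\setminus Z$ of the group of the log structure modulo $t^\ZZ$. Then $d\log$ maps the first of the following exact sequences on $U$ to the second:
\begin{equation}\label{res}
1\to\cO^\times\to\cG\to\cM_!\to0,\qquad
0\to\wt\Omega^1\to\Omega^1_{\log}\to\cR\to0 .
\end{equation}
Off $Z$, exactness is checked monomial by monomial. In a degree that lies in the relative interior of a cone $\eta$, the second sequence is the complexification of $0\to\langle\eta\rangle\to M\to M/\langle\eta\rangle\to0$, apart from the smooth factor. Along $Z$, the relation $d\log x_++d\log x_-=d\log f_\rho$ forces residues to vanish on $Z$.

Near $p\in S$, $X$ is the product of a disc and a connected cone of dimension two. The sheaves $\cO$ and $\wt\Omega^1$ are maximal Cohen--Macaulay there, and $U_p$ has the homotopy type of a double suspension of a connected space. Hence
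\begin{equation}\label{punct}
H^1(U_p,\cO)=H^1(U_p,\wt\Omega^1)=0,\qquad H^2(U_p,\ZZ)=0,\qquad \Pic U_p=0 .
\end{equation}

Let $\ZZ^e\subset\ZZ_{\wt Z}$ and $\cO^e\subset\cO_{\wt Z}$ be the subsheaves, viewed on $X$, of sections $g$ with $\sum\ell_jg(p_j)=0$ at each $p\in S$ on a joint. Duality on $\wt Z$ gives $\cO^e=\cExt^2(\cQ,\cO_X)$. Since $\sum\ell_jm_j=0$, we have complexes in degrees $0$ and $1$,
\[
\mathcal C=[\cM\to\ZZ^e],\qquad \cR^\bullet=[\cR_0\to\cO^e].
\]
On $U$ they are quasi-isomorphic to $\cM_!$ and $\cR$. Put $\EE=\mathbb H^1(X,\mathcal C)$, and let $q\colon\EE_\CC\to\mathbb H^1(X,\cR^\bullet)$ be the natural map.

\begin{proof}[Proof of Proposition~\ref{pcy}]
\textbf{Step 1} \emph{Admissible torsors.}
Let $a\in\EE$. If $p$ is not on a joint, then $a|_{U_p}=0$. If $p$ is on a joint, then $a|_{U_p}\in H^1(U_p,\cM_!)$ is the coboundary of some $\eps\in\ZZ^J$ with $\sum\ell_j\eps_j=0$.

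Consider the line bundle of Theorem~\ref{local}\,(2). Near $Z_j$, the sections $x_+^{-\eps_j}y_+$ and $x_-^{\eps_j}y_-$ agree up to a power of $t$. They trivialize the associated $\cG$-torsor, and so extend it across $Z_j\setminus\{p\}$. Up to the sign of $\eps$, the resulting torsor lifts $a|_{U_p}$. By \eqref{punct} it is the only lift. By construction, it extends to all orders on every local model.

It follows that the coboundary of $a$ in $H^2(U,\cO^\times)$ vanishes on each $U_p$. By \eqref{punct}, it comes from a unique class
\[
\partial a\in H^2(X,\cO^\times)\subset H^3(X,\ZZ).
\]
If $\partial a=0$, then $a|_U$ lifts to a $\cG$-torsor $\lambda$ on $U$. We call such torsors \emph{admissible}. They include all line bundles on $X$.

\smallskip
\textbf{Step 2} \emph{If $\lambda$ is admissible, then $d\log\lambda\in H^1(U,\Omega^1_{\log})$ kills $o$.}
The obstruction to extending $\lambda$ by one order lies in $H^2(U,\cO)$. This group injects into $\bigoplus H^2(U_p,\cO)$, because $H^2(X,\cO_X)=0$. Extensions over $U_p$ exist by Step 1, and are unique by \eqref{punct}. So $\lambda$ extends to $U_{n-1}$, and this extension lifts to order $n$ over each $U_p$.

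Now try to lift the deformation and the torsor together. The infinitesimal automorphisms of the pair form the Atiyah extension
\[
0\to\cO\to\mathcal A\to\Theta\to0 ,
\]
whose class is $d\log\lambda$. By \eqref{punct}, its direct image on $X$ is still exact. The obstruction for the pair is a class in $H^2(X,\mathcal A)$ that maps to $o$. Hence $o$ maps to zero in $H^3(X,\cO_X)$.

\smallskip
\textbf{Step 3} \emph{If $\zeta\in I^\perp$, its residue $\bar\zeta\in H^1(U,\cR)$ comes from $\mathbb H^1(X,\cR^\bullet)$.}
By Serre duality, the image of $\zeta$ in $\Ext^2(\cN',\cO_X)$ lifts to $\Ext^2(\cN_2,\cO_X)$. Near $p$, the sheaf $\cN_0$ is Cohen--Macaulay of dimension two, so $\cExt^2(\cN_0,\cO)=0$. By \eqref{quot}, the lift therefore comes, over $V_p$, from a section $g$ of $\cExt^2(\cQ,\cO)=\cO^e$.

On $U_p$ we have $T_X^\vee=\wt\Omega^1$, and the dual of \eqref{basic} is the second sequence in \eqref{res}. The dual of $0\to\cN_0\to\cN\to\cQ\to0$ is then $0\to\cR\to\cR_0\to\cO_Z\to0$. Thus $\bar\zeta|_{U_p}$ is, up to sign, the coboundary of $g$. The claim follows by Mayer--Vietoris.

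\smallskip
\textbf{Step 4} \emph{Hodge theory.}
The sheaf $\cM_\QQ$ is pulled back from the finite poset of strata. So it has a finite resolution by sums of constant sheaves on closed strata, beginning with $\bigoplus\QQ_{X_\rho}$. Replacing each constant sheaf by the structure sheaf gives a resolution of $\cR_0$: its piece in a monomial degree is a stalk of the first resolution, tensored with $\CC$.

Adding $\wt Z$ and the points of $S$, we represent $\mathcal C_\QQ$ by a complex $\mathcal J^\bullet$ of constant sheaves on projective varieties. We represent $\cR^\bullet$ by the corresponding complex of structure sheaves. Hence $\EE_\QQ$ has a mixed Hodge structure. Only the $H^0$ of the terms, and the $H^1$ of the slabs, contribute to it. The slabs are normal, so the weights are $0$ and $1$, and $W_0\EE_\QQ=H^1(\Gamma(X,\mathcal J^\bullet))$.

The projection $\EE_\CC\to\Gr^0_F\EE_\CC$ factors through $q$. The map $\mathbb H^1(X,\cR^\bullet)\to\Gr^0_F\EE_\CC$ is injective, because $H^1(X_\rho,\cO)=\Gr_F^0H^1(X_\rho)$. So $q$ is surjective, with kernel $F^1$.

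We claim that $\partial\colon\EE_\QQ\to H^3(X,\QQ)(1)$ is a morphism of mixed Hodge structures. A class in $H^2(X,\cO^\times)$ lies in $F^1H^3$, and its image in $\Gr^1_F=H^2(X,\wt\Omega^1)$ is its logarithmic derivative. By \eqref{punct}, $H^2(X,\wt\Omega^1)$ injects into $H^2(U,\wt\Omega^1)$. By \eqref{res},
\begin{equation}\label{compat}
\text{the image of $\partial a$ in $H^2(U,\wt\Omega^1)$ is the coboundary of $q(a)|_U$.}
\end{equation}
Hence $\partial F^0\subset F^1$ and $\partial F^1\subset F^2$.

It remains to show that $\partial W_0\subset W_2$. A class $a\in W_0$ is defined in the Zariski topology. So a multiple of $\partial a|_U$ comes from $H^2_{\rm Zar}(U,\cO^\times)$. Let $\wt X$ be a resolution of $\coprod X_\sigma$ whose fibres over $S$ have dimension at most one. The group $H^2_{\rm Zar}(\cO^\times)$ of a smooth variety is zero. So $\partial a$ vanishes on the preimage of $U$ in $\wt X$. Removing curves from $\wt X$ is injective on $H^3$, so $\partial a$ vanishes on $\wt X$. This means that $\partial a\in W_2$.

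\smallskip
\textbf{Step 5} \emph{Conclusion.}
Let $\zeta\in I^\perp$. By Steps 3 and 4, $\bar\zeta=q(a)|_U$ for some $a\in\EE_\CC$. The coboundary of $\bar\zeta$ is zero, so $\partial a\in F^2$ by \eqref{compat}. By strictness, we can change $a$ by an element of $F^1=\ker q$ so that $\partial a=0$. Then $a$ is a complex linear combination of integral classes in $\ker\partial$.

Subtract from $\zeta$ the corresponding combination of classes $d\log\lambda$. The remainder comes from $H^1(U,\wt\Omega^1)=H^1(X,\wt\Omega^1)$. This group is spanned by line bundles, because $H^2(X,\cO_X)=0$. By Step 2, $\zeta$ kills $o$. Hence $o\in I$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{KS} and Propositions~\ref{pfano} and~\ref{pcy}, a glued deformation of order $n-1$ lifts to order $n$ after a change of the local models in order $t^n$. These changes converge $t$-adically, and we obtain a formal deformation of $X$. In both cases $H^2(X,\cO_X)=0$, so an ample line bundle lifts. By GAGA and Grothendieck's existence theorem, the deformation is the completion of a projective $\CC[[t]]$-scheme.

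A singular point of the generic fibre must specialize to a point $p\in S$. There the completed local ring is that of a local model. By \S\ref{logdef} and Theorem~\ref{local}\,(3), the singularities are isolated and compound Du Val, hence Gorenstein terminal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A Gorenstein terminal Fano threefold is smoothable \cite{Na1}. A Gorenstein terminal Calabi--Yau threefold deforms to one with at worst ordinary double points \cite{NS}. Taking closures in the Hilbert scheme gives the first and last assertions.

Now let $X$ be Fano, and let each log datum be a disjoint union of zero-mutable data. We deform $s$ over $\CC[[\nu]]$, keeping $X$ fixed. Near a point $p$ of $Z$ on a joint, we require the form
\[
f_i=g_i\prod_{j\in J_{\mu_i}}\bigl((u-a_j\nu)^{\ell_j}+b_j(u,\nu)\xi_i\bigr).
\]
Here the $g_i$ are units satisfying the joint condition. The constant $a_j$ depends only on the part of the datum that contains $j$, and is different for different parts. Since each part is balanced, the joint condition holds.

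Lifts from one order in $\nu$ to the next exist locally. On overlaps they differ by sections of $\cN_1$. Every local section of $\cN_1$ at $p$ is realized by changing the $g_i$ and $b_j$. The vanishing $H^1(X,\cN_1)=0$ in Proposition~\ref{pfano} did not use zero-mutability, so the deformation of $s$ exists.

Over an algebraic closure of $\CC((\nu))$, the parts lie at different points of the joint, and the section is zero-mutable. This field is isomorphic to $\CC$, so the first assertion applies over it. Hence $X$ is smoothable.
\end{proof}

\section{Examples}\label{s5}

\subsection{The smallest case}

Take $m_1=(1,0)$, $m_2=(0,1)$, $m_3=(-1,-1)$, with all weights and kinks equal to one. Then $Y$ is the blow-up of $\mathbb P^2$ in three points. With $H$ the class of a line, $\alpha=H-E_1-E_2-E_3$ and $vv^*=b_1b_2b_3t$. By (b) and Lemma~\ref{reflection}, only multiples of $E_1$ and of $E_1^*=H-E_2-E_3$ contribute to $F_{m_1}$. So
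\[
F_{m_1}=(v+b_1\xi)\Bigl(1+\frac{v^*}{b_1\xi}\Bigr)=u+b_1\xi+\frac{b_2b_3t}{\xi}.
\]
As a function of $v$, the coefficient $u=v+b_1b_2b_3t/v$ has a pole, which the change of coordinate removes. The same function appears in the smoothing $xyz=t(u+b_1x+b_2y+b_3z)$, which for $x\neq0$ reads
\[
x\Bigl(y-\frac{b_3t}{x}\Bigr)\Bigl(z-\frac{b_2t}{x}\Bigr)=t\,F_{m_1}(x).
\]

\subsection{Three tangent branches}

Consider the log datum
\[
\bigl((6,1),2\bigr),\qquad \bigl((-4,3),3\bigr),\qquad \bigl((0,-1),11\bigr).
\]
Mutating at the third, second and first members in turn changes the weights to $(2,3,1)$, $(2,1,1)$ and $(0,1,1)$. So the datum is zero-mutable. Theorem~\ref{local} deforms the log structure with slab functions $u^2+\xi_1$, $u^3+\xi_2$ and $u^{11}+\xi_3$, for any admissible kinks, to a threefold with terminal singularities. All three branches are tangent to the joint. We know of no log crepant log resolution in this case.

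\subsection{Projective threefolds with a Tom point}

Let $\Sigma$ have rays $(1,0)$, $(0,1)$, $(-3,-2)$, with kinks $3,2,1$. Grade $\CC[\Sigma]$ by giving each $\xi_i$ degree one, and put $X=\operatorname{Proj}\CC[\Sigma][u,w]$. Then $\omega_X=\cO_X(-2)$. The slabs are planes, with slab bundles $\cO(3)$, $\cO(2)$, $\cO(1)$. The section
\[
f_1=(u^2+\xi_1w)(u+\xi_1),\qquad f_2=u^2-\xi_2^2,\qquad f_3=u+\xi_3
\]
meets the joint in one point, where it has the Tom log datum of \cite{CGR}. The curve $Z$ also has a node away from the joint. The Fano case of Theorem~\ref{main} applies.

The double cover of $X$ branched along a general member of $|\cO_X(4)|$ has trivial dualizing sheaf and $H^1(\cO)=0$. Its components are not toric, its joint is an elliptic curve, and the pulled-back section has two Tom points. The Calabi--Yau case of Theorem~\ref{main} applies to it.

\end{document}
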